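\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\pp}{\mathfrak p}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\size}{size}

\begin{document}

\begin{center}
{\LARGE Algebraic independence of values\\[4pt] of Hilbert quasi-modular forms.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
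\end{center}

\vspace{15pt}

\noindent{\footnotesize {\bf Abstract.} Nesterenko's theorem provides three algebraically independent numbers among $q,E_2(q),E_4(q),E_6(q)$. For Hilbert quasi-modular forms we prove lower bounds which grow with the degree $n\geq3$ of the field. If the $q$-parameters of a point are algebraic and generate a group of rank two, then at least $n$ values at this point are algebraically independent, unless the point comes from a subfield. In the split case, $E_2,E_4,E_6$ take at least $m$ algebraically independent values at any $m$ pairwise multiplicatively independent algebraic points of a group of rank two. We also treat higher ranks, and we prove the bound $(n-1)/2$ at all points but one of every line parallel to a coordinate axis.}

\section{Introduction.}

Let $K$ be a totally real number field, or a finite product of such fields, of dimension $n$ over $\QQ$. Through its $n$ homomorphisms $a\mapsto a_j$ to $\RR$ we identify $K\otimes\CC$ with $\CC^n$. We write $\tr$ for the sum of the coordinates, $\OO_K$ for the maximal order and $\OO_K^*$ for its dual. Let $\HH$ be the upper half-plane. To $z\in\HH^n$ we attach the numbers
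\[q^\nu=e^{2\pi\ii\tr(\nu z)}\qquad(\nu\in\OO_K^*)\]
and the abelian variety $A_z=\CC^n/(\OO_K+z\OO_K)$. Consider the values at $z$ of all the Hilbert quasi-modular forms with algebraic Fourier coefficients, for all the factors of $K$. We denote by $k(z)$ the algebraic closure in $\CC$ of the field that they generate, and we put
\[d(z)=\trdeg_\QQ k(z).\]

\noindent{\bf Definition.} The {\em rank} of $z$ is the rank $r$ of the multiplicative group of the $q^\nu$. Thus $1\leq r\leq n$, and
\begin{equation}\label{eq:z}
z=\beta_0+\beta_1\tau_1+\cdots+\beta_r\tau_r\qquad(\beta_j\in K,\ \tau_j\in\CC),
\end{equation}
where both $1,\tau_1,\ldots,\tau_r$ and $\beta_1,\ldots,\beta_r$ are linearly independent over $\QQ$. Put $\NN=\QQ\beta_1+\cdots+\QQ\beta_r$. As $\Im z\in\NN\otimes\RR$, we can and do take $\beta_1$ totally positive. We call $z$ {\em non-degenerate} if $\beta_1^{-1}\NN$ generates the algebra $K$.

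\medskip

A degenerate point is the image of a point for a smaller algebra by an affine map with coefficients in $K$. In particular the points of rank one lie on modular curves. For $K=\QQ$ we have the following theorem \cite{Nes}.

\begin{Theorem}[Nesterenko]\label{th:nes}
If $0<|q|<1$, at least three of the numbers $q$, $E_2(q)$, $E_4(q)$, $E_6(q)$ are algebraically independent.
\end{Theorem}

With an extension of this theorem in view, Pellarin \cite{Pel} introduced Hilbert quasi-modular forms and studied their differentially stable ideals. Fonseca \cite{Fon} related their values to periods, and conjectured that $d(z)\geq3$ for real quadratic $K$ outside the Hirzebruch--Zagier divisors. The classical lower bounds for fields of abelian periods, due to Chudnovsky \cite{Chu}, Vasil'ev \cite{Vas} and Grinspan \cite{Gri}, give two algebraically independent numbers. Much stronger results for periods over number fields have just been announced by OpenAI \cite{OAI}; see the account in \cite{Wan}. We do not use them. When the $q^\nu$ are algebraic, $A_z$ is not expected to be defined over a number field, and for $K=\QQ^n$ it never is \cite{BDGP}. At such points we know of no earlier bound exceeding three. Our main result is the following.

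\begin{Theorem}\label{th:two}
Let $n\geq3$ and let $z\in\HH^n$ be non-degenerate of rank $2$. Suppose that one of the following conditions holds.
\begin{itemize}
\item[(a)] The numbers $q^\nu$ are algebraic or, more generally, $1,\tau_1,\tau_2$ are linearly independent over $\Qb\cap\RR$.
\item[(b)] The factors of $A_z$ attached to the simple factors of $K$ are simple and pairwise non-isogenous.
\end{itemize}
Then $d(z)\geq n$.
\end{Theorem}

For example, if $K=\QQ(\alpha)$ with $\alpha$ totally positive, the theorem applies to $z_j=\frac{\ii}{2\pi}(\log2+\alpha_j\log3)$. The points with algebraic $q^\nu$ to which it applies are dense in $\HH^n$. The case $K=\QQ^m$ concerns the classical Eisenstein series.

\begin{Corollary}\label{co:eis}
Let $q_1,\ldots,q_m$ be pairwise multiplicatively independent algebraic numbers, with $0<|q_j|<1$, contained in a multiplicative group of rank $2$. Then
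\[\trdeg_\QQ\QQ\bigl(E_2(q_j),E_4(q_j),E_6(q_j):1\leq j\leq m\bigr)\geq m.\]
More precisely, there are weights $k_j\in\{2,4,6\}$ such that $E_{k_1}(q_1),\ldots,E_{k_m}(q_m)$ are algebraically independent.
\end{Corollary}

One may take $q_j=2^{-1}3^{-j}$. In higher rank we have the next result, which covers all fields of prime degree and all fields with symmetric Galois group.

\begin{Theorem}\label{th:r}
Let $K$ be a field whose only subfields are $\QQ$ and $K$, and let $z\in\HH^n$ have rank $r$, with $2\leq r<n$. Suppose that $A_z$ is simple; this is automatic if some $z_j$ is transcendental, and hence if the $q^\nu$ are algebraic. Then
\[d(z)\geq\tfrac16\,n^{1/(r-1)},\qquad\mbox{and}\qquad d(z)\geq3\ \mbox{ if }\ r<2\sqrt n-1.\]
\end{Theorem}

The last theorem has no hypothesis on the rank or on the endomorphisms.

\begin{Theorem}\label{th:line}
Let $K$ be a field. If $z,z^*\in\HH^n$ differ in exactly one coordinate, then the compositum $k(z)k(z^*)$ has transcendence degree at least $n-1$.
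\end{Theorem}

\begin{Corollary}\label{co:line}
Let $K$ be a field. On each complex line parallel to a coordinate axis, the inequality $d(z)\geq(n-1)/2$ fails for at most one $z\in\HH^n$. It holds whenever exactly $n-1$ of the coordinates of $z$ are purely imaginary.
\end{Corollary}

These results fall short of the full analogue of Theorem \ref{th:nes}. They give no bound at a prescribed general point of rank $n$, so that Fonseca's conjecture is not proved here. Moreover the expected value of $d(z)$ at a sufficiently general point with algebraic $q^\nu$ is $3n$ rather than $n$.

Our proof makes no construction at the cusp. If $z=\tau_1+\alpha\tau_2$, multiplication by $z$ raises the degree of a polynomial in $\alpha$ by one only. Hence the $2b+1$ periods
\[1,\ \alpha,\ \ldots,\ \alpha^b,\qquad z,\ z\alpha,\ \ldots,\ z\alpha^{b-1}\]
of $A_z$ lie in a complex space of dimension $b+1$. They span a real subtorus in which all directions but one are complex. We show that, on this subtorus, theta functions and their derivatives are extremely close to a space of small dimension. Gelfond's method turns this into algebraic independence.

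The general scheme is that of Chudnovsky and Vasil'ev for periods, and of Masser--W\"ustholz \cite{MW}, Waldschmidt \cite{Wal} and Philippon \cite{PhC} for large transcendence degrees. We use Philippon's zero estimate \cite{PhZ}, and the device of Chudnovsky and Diaz \cite{Dia} of differentiating the coefficients of the auxiliary function. Results obtained in this way usually carry a Diophantine ``technical hypothesis''. Here a gap argument removes it.

\subsection{Plan of the article.}

Section \ref{s:qm} describes $k(z)$ in terms of de Rham cohomology. Section \ref{s:def}, where modular forms do not appear, contains the transcendence argument. Theorems \ref{th:two} and \ref{th:r} are proved in Section \ref{s:rank}, and Theorem \ref{th:line} in Section \ref{s:line}. The appendix proves the criterion of algebraic independence that we need.

\section{Quasi-modular forms and periods.}\label{s:qm}

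\noindent{\bf Definition} \cite{Pel}. Let $K$ be a field. A holomorphic function $\phi$ on $\HH^n$ is {\em quasi-modular} of weight $(k_1,\ldots,k_n)\in\ZZ^n$ if there is a polynomial $P$, with coefficients holomorphic in $z$, such that
\[\phi\Bigl(\frac{az+b}{cz+d}\Bigr)=\prod_j(c_jz_j+d_j)^{k_j}\,P\Bigl(\frac{c_1}{c_1z_1+d_1},\ldots,\frac{c_n}{c_nz_n+d_n}\Bigr)\]
for all $\bigl(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\bigr)\in{\rm SL}_2(\OO_K)$. For $K=\QQ$ one adds the usual condition at infinity, and these forms generate $\CC[E_2,E_4,E_6]$.

\medskip

We identify $H_1(A_z,\QQ)$ with $K^2$, the pair $(x,y)$ corresponding to the period $x+zy$. Thus $x_1,\ldots,x_n,y_1,\ldots,y_n$ are coordinates on $H_1(A_z,\CC)$. The following is a form of the relation with periods studied in \cite{Fon}.

\begin{Proposition}\label{pr:dR}
The variety $A_z$ has a model over $k(z)$ for which the linear forms $2\pi\ii(x_j+z_jy_j)$ and $y_j$, $1\leq j\leq n$, are a basis of $H^1_{\rm dR}(A_z/k(z))$.
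\end{Proposition}

\noindent{\bf Proof.} We may suppose that $K$ is a field. The functions
\[\vartheta_a(u)=\sum_{\nu\in a+4\OO_K}e^{2\pi\ii\tr(\nu^2z/8+\nu u)}\qquad(a\in\OO_K^*/4\OO_K)\]
are a basis of the sections of the fourth power of an ample line bundle, so they embed $A_z$ in a projective space. Up to rational factors, their Taylor coefficients in the variables $2\pi\ii u_j$ are the series
\[\Theta_{a,b}(z)=\sum_{\nu\in a+4\OO_K}\nu_1^{b_1}\cdots\nu_n^{b_n}e^{2\pi\ii\tr(\nu^2z/8)}.\]
Write $b=b'+2b''$ with $b'\in\{0,1\}^n$, and put $\partial_j=(2\pi\ii)^{-1}\partial/\partial z_j$. Then $\Theta_{a,b}=(8\partial)^{b''}\Theta_{a,b'}$. By the transformation formula of theta functions (see \cite{Boy}), the vector $(\Theta_{a,b'})_a$ is modular of weight $(b'_j+1/2)_j$ for the metaplectic cover of ${\rm SL}_2(\OO_K)$, which acts through a finite group of matrices with algebraic entries. Let $\phi$ run through the finite orbit of $\Theta_{a,b'}$. Differentiating the transformation formula, we see that the elementary symmetric functions of the $(\partial^{b''}\phi)^2$ are quasi-modular. Their Fourier coefficients are algebraic. Hence $\Theta_{a,b}(z)\in k(z)$.

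A polynomial relation between power series over $k(z)$ is a linear system over $k(z)$ in the coefficients of the relation. Therefore the embedded variety $A_z$, with its origin, is defined over $k(z)$, and so is every rational function whose Taylor series in the $2\pi\ii u_j$ has coefficients in $k(z)$. Choose $a$ with $\vartheta_a(0)\neq0$. The differentials of the first and second kind
\[2\pi\ii\,du_j,\qquad d\Bigl(\frac1{2\pi\ii}\frac{\partial\log\vartheta_a}{\partial u_j}\Bigr)\]
are then defined over $k(z)$. Their periods along $(x,y)$ are $2\pi\ii(x_j+z_jy_j)$ and $-4y_j$. This proves the proposition.

\section{Spaces of periods of small defect.}\label{s:def}

In this section $A$ is an abelian variety of dimension $g$ over an algebraically closed field $k\subset\CC$. We put $\Lambda=H_1(A(\CC),\ZZ)$ and $H=\Lambda\otimes\QQ$, and we fix a norm on $H_\CC$. Let $J$ be the complex structure of $H_\RR$ and $F$ the kernel of $H_\CC\to\Lie A(\CC)$. Let $p:G\to A$ be the universal vector extension. Then $G(\CC)=H_\CC/\Lambda$, and $\Lie G$ is a $k$-structure on $H_\CC$, dual to $H^1_{\rm dR}(A/k)$.

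For a $\QQ$-subspace $X$ of $H$ we put
\[\ell=\dim X,\qquad f=\dim(X_\CC\cap F),\qquad\delta=\ell-2f.\]
The {\em defect} $\delta$ is the codimension of $X_\RR\cap JX_\RR$ in $X_\RR$. It vanishes exactly when $X$ is the homology of an abelian subvariety.

\medskip

\noindent{\bf Definition.} A positive integer $t$ is {\em obstructed} if there are a complex structure $J'$ on $H_\RR$ commuting with $\End A$, and an element $\eps\in\End\Lambda$ commuting with $J'$, such that
\begin{equation}\label{eq:obs}
\|J'-J\|\leq e^{-t},\qquad\|\eps\|\leq t^{2g+1},\qquad\dim\eps X<\frac{\ell}{2g}\rk\eps.
\end{equation}
The space $X$ is {\em admissible} if, for every $a>1$, there are arbitrarily large integers $t$ such that $[t,t^a]$ contains no obstructed integer.

\medskip

An $\eps$ satisfying (\ref{eq:obs}) is neither zero nor invertible on $H$. The aim of this section is the following statement.

\begin{Proposition}\label{pr:main}
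Suppose that $g\leq\ell<2g$, that $\delta>0$ and that $X$ is admissible. If $X_\CC$ is defined over $k$ in $\Lie G$, then
\[\trdeg_\QQ k\geq\frac{\ell(2g-\ell)}{g\delta}.\]
\end{Proposition}

The letter $c$ denotes positive constants depending only on the fixed data; its value may change from line to line.

\subsection{Theta functions on a real subtorus.}

Let $\overline G$ be Serre's compactification \cite{Ser}. It is the projective bundle over $A$ of an extension of trivial bundles, and its divisor at infinity $G_\infty$ is nef. We fix a symmetric very ample line bundle $\LL$ on $A$ such that ${\cal M}=p^*\LL\otimes\OO(G_\infty)$ is very ample.

Choose coordinates $u_1,\ldots,u_g$ on $\Lie A(\CC)$ in which the Hermitian form of $\LL$ is the standard one. Let $v_j$ be the linear form on $H_\CC$ equal to $\bar u_j$ on $H_\RR$. The space $R(D,L)$ of sections of $p^*\LL^D\otimes\OO(LG_\infty)$ consists of the entire functions $s(u,v)$, polynomial of degree at most $L$ in $v$, such that
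\[s(u+\omega,v+\bar\omega)=\chi(\omega)^De^{\pi D(u\cdot\bar\omega+|\omega|^2/2)}s(u,v)\]
for all periods $\omega$. Here $\chi$ is the semicharacter of $\LL$, with values $\pm1$.

The formula $\nabla=d-\pi D\,v\cdot du$ defines a connection on $p^*\LL^D$, and $\nabla_w$ maps $R(D,L)$ to $R(D,L+1)$ for $w\in H_\CC$. So $\nabla$ is algebraic. The regular functions on $G$ are constant \cite{Bri}, hence its regular $1$-forms are invariant. Therefore $\nabla$ is the only algebraic connection compatible with $[-1]$, and it is defined over $k$.

On $H_\RR/\Lambda$, the connection is unitary for the pointwise norm $|s(u,\bar u)|e^{-\pi D|u|^2/2}$, which we denote by $|s|$. Let $\|s\|$ be the $L^2$ norm on this torus, and $\|s\|_X$ the $L^2$ norm on the subtorus $X_\RR/(X\cap\Lambda)$.

\begin{Lemma}\label{le:an}
Let $1\leq D\leq L\leq U$ be integers. There is a subspace $R_0\subset R(D,L)$, of codimension at most $c(DL)^f(DU)^{\delta/2}$, such that
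\[|Ps(0)|\leq\bigl(c(L+j)\bigr)^{j+c}e^{-U}\|s\|\]
for every $s\in R_0$ and every product $P$ of $j$ operators $\nabla_w$ with $w\in X_\CC$, $|w|\leq1$.
\end{Lemma}

\noindent{\bf Proof.} {\bf (1)}. The operator $a=\nabla_{\partial/\partial v_1}$ has adjoint $a^*=-\nabla_{\partial/\partial u_1}$, and $[a,a^*]=\pi D$. For $s\in R(D,L)$ we have
\[\prod_{i=0}^L(a^*a-i\pi D)\,s=(a^*)^{L+1}a^{L+1}s=0.\]
Thus $s$ is an orthogonal sum of eigenvectors of $a^*a$ with eigenvalues at most $\pi DL$, and both $\|as\|^2$ and $\|a^*s\|^2$ are at most $\pi D(L+1)\|s\|^2$. The same argument applies on the subtorus to each complex line contained in $X'=X_\RR\cap JX_\RR$. For $|w|\leq1$ we obtain
\begin{equation}\label{eq:bern}
\|\nabla_ws\|\leq c\sqrt{DL}\,\|s\|,\qquad\mbox{and}\qquad\|\nabla_ws\|_X\leq c\sqrt{DL}\,\|s\|_X\quad\mbox{if }w\in X'.
\end{equation}
On a fixed torus, a smooth function is bounded by a constant times the sum of the $L^1$ norms of its derivatives up to a fixed order. We apply this Sobolev inequality to $|Ps|^2$, whose derivatives are sums of scalar products of covariant derivatives of $Ps$. For any product $P$ of $j$ operators $\nabla_w$ with $w\in H_\CC$, $|w|\leq1$, we find
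\begin{equation}\label{eq:sup}
\sup|Ps|\leq\bigl(cD(L+j)\bigr)^{j/2+c}\|s\|.
\end{equation}

\noindent{\bf (2)}. Write $X_\RR=X'\oplus X''$ and fix bases $(w'_i)$ and $(w''_i)$ of unit vectors of these spaces, which have dimensions $2f$ and $\delta$. Tile $X_\RR$ by boxes with sides
\[\rho'=\varsigma/\sqrt{DL}\ \mbox{ along the }w'_i,\qquad\rho''=\varsigma/\sqrt{DU}\ \mbox{ along the }w''_i,\]
where $0<\varsigma<1$ will be a small constant. The boxes which meet a fixed fundamental domain cover the subtorus with bounded multiplicity. Their number is at most $c\varsigma^{-\ell}(DL)^f(DU)^{\delta/2}$.

On each of them we use the unitary frame obtained by parallel transport along rays from the centre. The curvature is $O(D)$, so the coefficients of the connection in this frame are $O(D\rho')$. Let $R_0$ be the space of those $s$ which have mean zero on every box. For $s\in R_0$, Poincar\'e's inequality on the boxes gives
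\[\|s\|_X\leq c\Bigl(\rho'\sum_i\|\nabla_{w'_i}s\|_X+\rho''\sum_i\|\nabla_{w''_i}s\|_X+D\rho'^2\|s\|_X\Bigr).\]
By (\ref{eq:bern}), the first and last terms are at most $c\varsigma\|s\|_X$. For small $\varsigma$ we conclude that $\|s\|_X\leq c\rho''\|\nabla_ws\|_X$ for one of the vectors $w=w''_i$.

As $\nabla_w$ is skew-symmetric, the sequence $\|\nabla_w^js\|_X$ is logarithmically convex. Together with (\ref{eq:sup}) this gives
\[\|s\|_X\leq(c\rho'')^U\|\nabla_w^Us\|_X\leq(c\varsigma)^U(cDU)^c\|s\|,\]
with constants independent of $\varsigma$. Since $D\leq U$, we can fix $\varsigma$ so that $\|s\|_X\leq e^{-2U}\|s\|$.

\medskip

\noindent{\bf (3)}. For $P$ as in the statement, (\ref{eq:sup}) yields
\[\|Ps\|_X^2\leq\|P^*Ps\|_X\,\|s\|_X\leq\bigl(c(L+j)\bigr)^{2j+c}e^{-2U}\|s\|^2.\]
The Sobolev inequality on the subtorus completes the proof.

\subsection{The zero estimate.}

We choose over $k$: sections $\vartheta_0,\ldots,\vartheta_g$ of $\LL$ such that $\vartheta_0(0)\neq0$ and the $\vartheta_j/\vartheta_0$ are local coordinates at $0$; vectors $w_1,\ldots,w_g$ of $\Lie G$ lifting a basis of $\Lie A$; and a basis $\xi_1,\ldots,\xi_\ell$ of $W=X_\CC$. For a large integer $t$ we put
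\[D=\lceil t^{\ell/g-1}\rceil\leq t,\qquad T=Ct,\]
where $C$ is an integer to be fixed in Lemma \ref{le:zero}. In multi-index notation, consider
\[s_{\lambda,\mu}=\vartheta^\lambda\,\nabla_w^\mu\vartheta_0\in R(D,t)\qquad(|\lambda|=D-1,\ |\mu|\leq t).\]
The term of highest degree in $v$ of $s_{\lambda,\mu}$ is $\vartheta^\lambda\vartheta_0\prod_j(-\pi v\cdot u(w_j))^{\mu_j}$. So these sections are linearly independent. Their number $N_0$ is at least $(Dt)^g/g!^2\geq t^\ell/g!^2$, and $\|s_{\lambda,\mu}\|\leq e^{ct\log t}$ by (\ref{eq:sup}). Let $M$ be the matrix with columns $(\lambda,\mu)$, rows $\iota$ with $|\iota|\leq2gT$, and entries
\[\bigl(\vartheta_0^{-D}\,\nabla_\xi^\iota s_{\lambda,\mu}\bigr)(0).\]
Its kernel consists of the combinations which vanish at $0$ to order $>2gT$ along $W$.

The {\em size} of a polynomial over $\ZZ$ is the sum of its degree and of the logarithm of its largest coefficient in absolute value. The ring of the affine open set $\vartheta_0\neq0$ of $G$ is finitely generated over $k$ and stable under invariant derivations. Moreover
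\[\nabla_w(\vartheta_0^D\phi)=\vartheta_0^D\bigl(\partial_w\phi+D\phi\,\nabla_w\vartheta_0/\vartheta_0\bigr).\]
By induction on the number of derivations, there is a tuple $\theta\in k^m$, independent of $t$, such that the entries of $M=M(\theta)$ are polynomials in $\theta$ over $\ZZ$, of degree $O(t)$ and size $O(t\log t)$.

We enlarge $\theta$ so that all the preceding algebraic data, the formulas for translations on $G$ and the endomorphisms of $A$ are defined over $\QQ(\theta)$. Let $V$ be the Zariski closure of $\theta$ over $\QQ$. The data spread out over a smooth dense open subset of $V$, which contains a complex neighbourhood of the generic point $\theta$. For $\theta'\in V(\CC)$ near $\theta$ we thus obtain $A',G',W'$ and a matrix $M(\theta')$. The specialized sections $s_{\lambda,\mu}$ are still independent, by the same argument. We identify $H_1(A',\ZZ)$ with $\Lambda$. The complex structure $J'$ and the subspaces $F',W'$ of $H_\CC$ vary smoothly with $\theta'$, and $J'$ commutes with $\End A$.

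\begin{Lemma}\label{le:zero}
If $C$ is large enough, and if $t$ is large and not obstructed, then $M(\theta')$ is injective for every $\theta'\in V(\CC)$ with $|\theta'-\theta|\leq e^{-2t}$.
\end{Lemma}

\noindent{\bf Proof.} Otherwise a non-zero $s\in R(D,t)$ on $G'$ vanishes at $0$ to order $>2gT$ along $W'$. Put $N=\lfloor\sqrt{t/D}\rfloor$. Then $\vartheta_0^{t-N^2D}s(Nu,Nv)$ is a non-zero section of ${\cal M}^t$, and it vanishes to the same order on the group $\Sigma$ of $N$-torsion points. For large $t$, uniformly in $\theta'$, it is a form of degree $t$ in the projective coordinates.

Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{PhZ} states that, for such a form, there is a connected algebraic subgroup $G_1\neq G'$ with
\begin{equation}\label{eq:phi}
T^b\,{\rm card}\bigl((\Sigma+G_1)/G_1\bigr)\deg G_1\leq c\,t^{{\rm codim}\,G_1},\qquad b=\dim\frac{W'}{W'\cap\Lie G_1}.
\end{equation}
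The constant depends only on $g$, on $\deg G'$ and on the degree of the formulas for translations. It is therefore independent of $\theta'$ and $C$.

Put $B=p(G_1)$ and $h=g-\dim B$. The group $G_1$ is an extension of $B$ by a vector group, so that
\[H_1(B,\CC)\subset\Lie G_1\subset H_1(B,\CC)+F'.\]
Hence $h>0$. If $b_1$ is the codimension of the first inclusion, then ${\rm codim}\,G_1=2h-b_1$. The cardinality in (\ref{eq:phi}) is at least $N^{2h}\geq(t/4D)^h$. As $p^*\LL$ and $G_\infty$ are nef and the fibres of $G_1\to B$ are linear, we also have $\deg_\LL B\leq\deg G_1\leq ct^{2g}$.

Let $\eps$ be the projector on the orthogonal complement of $H_1(B,\QQ)$, multiplied by the exponent of $\LL|_B$. This exponent is at most $\deg_\LL B$, and $\eps$ is an endomorphism of $A'$ \cite[\S5.3]{BL}. Thus $\eps$ commutes with $J'$, has rank $2h$, and satisfies $\|\eps\|\leq t^{2g+1}$. Also $\|J'-J\|\leq e^{-t}$. It remains to prove the last inequality of (\ref{eq:obs}), which will contradict the hypothesis on $t$.

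The space $W'$ has a basis within $ce^{-2t}$ of a fixed basis of $X\cap\Lambda$. If $b=0$, then $\eps W'\subset F'$. The images by $\eps$ of the fixed basis are then lattice vectors at distance $o(1)$ from $F'$. They vanish, and $\dim\eps X=0$.

Suppose that $b\geq1$. A non-zero integer minor remains non-zero under a perturbation $O(t^ce^{-2t})$, so
\[b\geq\dim\eps W'-b_1\geq\dim\eps X-b_1.\]
Since $T^b\geq Ct^b$, inequality (\ref{eq:phi}) gives $Ct^{\dim\eps X}\leq c(tD)^h\leq ct^{h\ell/g}$. For $C>c$ we get $\dim\eps X<h\ell/g$, as required.

\subsection{Proof of Proposition \ref{pr:main}.}

We fix $C$ as in Lemma \ref{le:zero}, and put
\[d=\dim V,\qquad\kappa=1+\frac{\ell(2g-\ell)}{g\delta},\qquad U=\lceil\eta t^\kappa\rceil,\]
where $\eta>0$ is a small constant. Let $t$ be large and not obstructed. We apply Lemma \ref{le:an} with $L=t$. Since $2f+\delta=\ell$, the choice of $\kappa$ gives
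\[\rho:={\rm codim}\,R_0\leq c(Dt)^f(DU)^{\delta/2}\leq c\eta^{\delta/2}t^\ell\leq c\eta^{\delta/2}N_0.\]
So $M(\theta)=M_0+M_1$, with $\rk M_0\leq\rho$ and $\|M_1\|\leq e^{-U+ct\log t}$.

Among the sets of $\rk M_0$ rows of $M_0$, choose one, $I$, spanning the largest volume. By Cramer's rule, every row of $M_0$ is a combination of these with coefficients of modulus at most $1$. Let $M_I$ be the corresponding submatrix of $M$. For the supremum norm and all $x\in\CC^{N_0}$ we get
\begin{equation}\label{eq:rows}
|M(\theta)x|\leq\rho\,|M_I(\theta)x|+e^{-U+ct\log t}|x|.
\end{equation}

We may suppose that $\theta_1,\ldots,\theta_d$ are algebraically independent. We look for a non-zero $x\in\ZZ[Y_1,\ldots,Y_d]^{N_0}$, of partial degrees at most $t$, such that $M_I(\theta)x(\theta)=0$. Clear denominators and use a fixed basis of $\QQ(\theta)$ over $\QQ(\theta_1,\ldots,\theta_d)$. We obtain at most $c\rho t^d$ linear equations in $N_0(t+1)^d$ unknowns, with integer coefficients bounded by $e^{ct\log t}$. We fix $\eta$ so that there are at least twice as many unknowns as equations. Siegel's lemma provides a solution $x$ of size $O(t\log t)$. The identity $M_Ix=0$ then holds on $V$, and $Y_1,\ldots,Y_d$ are analytic coordinates on $V(\CC)$ near $\theta$.

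Let $\theta'\in V(\CC)$ satisfy $|\theta'-\theta|\leq\exp(-\eta t^\kappa)$. Let $\tilde x$ be a partial derivative of $x$, of least total order, which does not vanish at $\theta'$. Its size is $O(t\log t)$. By Leibniz's rule $M_I(\theta')\tilde x(\theta')=0$. Hence $|M_I(\theta)\tilde x(\theta)|\leq e^{-U+ct\log t}$, and by (\ref{eq:rows}) a bound of the same form holds for $M(\theta)\tilde x(\theta)$. On the other hand $M(\theta')\tilde x(\theta')\neq0$ by Lemma \ref{le:zero}. Some coordinate of $M\tilde x$ is therefore a polynomial $Q\in\ZZ[Y_1,\ldots,Y_m]$ with
\begin{equation}\label{eq:Q}
\size Q\leq ct\log t,\qquad Q(\theta')\neq0,\qquad|Q(\theta)|\leq\exp(-\eta t^\kappa/2).
\end{equation}
As $X$ is admissible, Lemma \ref{le:crit} of the appendix gives $d\geq\kappa-1$. The proposition is proved.

\section{Points of small rank.}\label{s:rank}

We return to $A=A_z$, $H=K^2$ and $g=n$, with $z$ written as in (\ref{eq:z}).

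\subsection{Construction of the spaces of periods.}

Let $X_1,X_2$ be $\QQ$-subspaces of $K$ with $\NN X_2\subset X_1$, and put
\[X=\{(x,y)\in K^2:\ x+\beta_0y\in X_1,\ y\in X_2\}.\]
Since $x+zy=(x+\beta_0y)+(z-\beta_0)y$, we have
\[X_\CC=\{(x,y):\ 2\pi\ii(x+zy)\in X_1\otimes\CC,\ y\in X_2\otimes\CC\}.\]
By Proposition \ref{pr:dR}, this space is defined over $k(z)$. As $F$ is given by $x+zy=0$,
\begin{equation}\label{eq:ld}
\ell=\dim X_1+\dim X_2,\qquad\delta=\dim X_1-\dim X_2.
\end{equation}

For Theorem \ref{th:two} we put $\alpha=\beta_2/\beta_1$ and $b=\lfloor n/2\rfloor$, and we take
\begin{equation}\label{eq:X}
X_1=\beta_1\langle1,\alpha,\ldots,\alpha^b\rangle,\qquad X_2=\langle1,\alpha,\ldots,\alpha^{b-1}\rangle.
\end{equation}
As $\alpha$ generates $K$, its coordinates $\alpha_j$ are distinct, $\ell=2b+1$ and $\delta=1$. If $K_1$ is a direct factor of $K$ of dimension $m$, the projection of $X$ to $K_1^2$ has dimension
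\begin{equation}\label{eq:proj}
\min(m,b+1)+\min(m,b)=\min(2m,\ell).
\end{equation}
In particular, if $\ker\eps=K_2^2$ for a direct factor $K_2$ of $K$, then $\dim\eps X=\min(\rk\eps,\ell)$ and $\eps$ does not satisfy (\ref{eq:obs}).

\subsection{Admissibility.}

In this subsection we are in one of two situations.
\begin{itemize}
\item[(I)] $n\geq3$, the point $z$ is non-degenerate of rank $2$, and $X$ is given by (\ref{eq:X}).
\item[(II)] $K$ is as in Theorem \ref{th:r}, $2\leq r<n$, and $X$ is any subspace of $H$.
\end{itemize}
Let $t$ be large. An algebraic number is {\em controlled} if its degree is at most $c$ and its height at most $t^c$. A complex number is {\em approximable} at $t$ if it is within $e^{-t/c}$ of a controlled number. Non-zero controlled numbers have modulus between $t^{-c}$ and $t^c$. So if a non-zero polynomial of bounded degree with controlled coefficients is $O(t^ce^{-t})$ at $\xi$, then $\xi$ is approximable.

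There are unique real numbers $a_j,b_j$ such that
\[z_j=a_jz_1+b_j\qquad(1\leq j\leq n).\]
They are rational functions of $z$ and $\bar z$, so they are approximable when all the $z_j$ are.

\begin{Lemma}\label{le:app}
If $t$ is large and obstructed, all the $a_j,b_j$ are approximable at $t$.
\end{Lemma}

\noindent{\bf Proof.} Let $J',\eps$ satisfy (\ref{eq:obs}). As $J'$ commutes with $K$, it is the complex structure of a point $z'\in\HH^n$ with $|z'-z|\leq ce^{-t}$. In $H_\RR=(\RR^2)^n$, the matrix of $\eps$ consists of $2\times2$ blocks $\eps_{ij}$ with real controlled entries. The Galois group of $\Qb/\QQ$ permutes these blocks as it permutes the indices.

The block $\eps_{ij}$ maps the non-real line $\CC(-z'_j,1)$ into $\CC(-z'_i,1)$. So it is zero or invertible. In the second case it gives a real homography $\gamma_{ij}$, with controlled coefficients, such that $z'_i=\gamma_{ij}(z'_j)$. Call a block {\em essential} if it is non-zero with $i\neq j$, or non-scalar with $i=j$.

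\medskip

\noindent{\bf Situation (I)}. Write $z_j=Z_j(\tau_1,\tau_2)$, where $Z=\beta_0+\beta_1(T_1+\alpha T_2)$. For an essential block, clearing the denominator in $Z_i=\gamma_{ij}(Z_j)$ gives a real polynomial $P_{ij}(T_1,T_2)$ with controlled coefficients, which is $O(t^ce^{-t})$ at $(\tau_1,\tau_2)$. It is irreducible over $\RR$. Indeed, for $i\neq j$, $Z_i$ and $Z_j$ are affine coordinates and $\gamma_{ij}$ is invertible. For $i=j$, it is a non-zero polynomial of degree at most $2$ in $Z_i$ with the non-real root $z'_i$. Either $P_{ij}$ is linear, or its quadratic part is proportional to $(T_1+\alpha_iT_2)(T_1+\alpha_jT_2)$.

Suppose that some $P_{ij}$ is linear; then $i\neq j$. Each $z_l$ is a fixed real algebraic affine combination of $z_i$ and $z_j$. Up to $O(t^ce^{-t})$, it is therefore a real controlled affine function of $z_j$, and hence of $z_1$. Taking imaginary and real parts, we see that $a_l$ and $b_l$ are approximable.

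Suppose next that two essential blocks have different sets $\{i,j\}$ and give quadratic polynomials. These polynomials are coprime. Eliminating $T_1$ or $T_2$ between them, we see that $\tau_1$ and $\tau_2$ are approximable, and so are the $z_j$.

In the remaining case, the essential blocks, if any, all have the same set of indices. We show that this contradicts (\ref{eq:obs}). This set is Galois stable. Thus $K=K_0\times K'$ with $\dim K_0\leq2$, and $\eps=\eps_0\oplus\eps'$, where $\eps'$ is the multiplication by an element of $K'$. The rank of $\eps_0$ is even. By the observation following (\ref{eq:proj}), we may suppose that $\dim K_0=2$ and $\rk\eps_0=2$. Put $\rk\eps'=2m$. By (\ref{eq:proj}),
\[\dim\eps X\geq\max\bigl(\min(2m,\ell),\ \min(2m+4,\ell)-2\bigr).\]
The right side is $2m+2$ for $m\leq b-2$, is $2b-1$ for $m=b-1$, is $2b$ for $m=b$, and is $\ell$ for $m>b$. For odd $n$ we have $\ell/n=1$ and $b\geq1$. For even $n$ we have $\ell/n\leq5/4$ and $b\geq2$. In all cases $\dim\eps X\geq(m+1)\ell/n$, contrary to (\ref{eq:obs}).

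\medskip

\noindent{\bf Situation (II)}. As $\eps$ is neither zero nor invertible, it is not in $K$, and some block is essential. If a diagonal block is essential, they all are, and all the $z'_j$ are controlled. Otherwise join $i\neq j$ when $\eps_{ij}\neq0$. This graph is Galois invariant and has an edge. The Galois action on the indices is primitive, by the hypothesis on $K$, so the graph is connected. Composing the $\gamma_{ij}^{\pm1}$ along paths, we obtain real controlled homographies $\gamma_j$ with $z'_j=\gamma_j(z'_1)$.

Suppose that $\gamma_i$ and $\gamma_j$ have the same pole in ${\mathbb P}^1$, with $i\neq j$. Then $\gamma_i\gamma_j^{-1}$ is affine, and it is the composite along a path of length less than $2n$ from $j$ to $i$. The conjugate paths also have affine composites, and by primitivity they connect all the indices. Hence each $z'_l$ is a real controlled affine function of $z'_1$, which gives the result.

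If the poles are distinct, the functions $1,\gamma_1,\ldots,\gamma_n$ are linearly independent. Since $r<n$, there is a fixed non-trivial relation $\lambda_0+\sum\lambda_jz_j=0$ over $\Qb$. The numerator of $\lambda_0+\sum\lambda_j\gamma_j$ is a non-zero controlled polynomial, and it is $O(t^ce^{-t})$ at $z_1$. So $z_1$ is approximable, and applying the $\gamma_j$ we see that all the $z_j$ are. The lemma is proved.

\begin{Lemma}\label{le:adm}
The space $X$ is admissible if one of the $a_j,b_j$ is transcendental. It is also admissible if $A_z$ satisfies condition (b) of Theorem \ref{th:two}.
\end{Lemma}

\noindent{\bf Proof.} We first show that $X$ is admissible if a fixed transcendental number $\xi$ is approximable at every large obstructed $t$. Otherwise there are $a>1$ and an infinite sequence of obstructed integers with $t_i<t_{i+1}\leq(t_i+1)^a$. The approximations of $\xi$ at $t_i$ and $t_{i+1}$ have bounded degree and height $t_i^{O(1)}$, and they differ by at most $2e^{-t_i/c}$. By Liouville's inequality they are equal for large $i$. Then $\xi$ is algebraic, a contradiction.

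The first assertion now follows from Lemma \ref{le:app}. For the second, we may suppose that all the $a_j,b_j$ are algebraic. Under (b), the kernel in $H$ of an endomorphism of $A_z$ is $K_2^2$ for a direct factor $K_2$ of $K$. In both situations, an $\eps$ satisfying (\ref{eq:obs}) therefore does not commute with $J$. For some $i,j$, the determinant of the vectors $(-z_i,1)$ and $\eps_{ij}(-z_j,1)$ is then non-zero. It is $O(t^ce^{-t})$, and it is a polynomial in $z_1$ of degree at most $2$ with controlled coefficients. If $z_1$ is algebraic, this is impossible for large $t$. If not, we take $\xi=z_1$.

\subsection{Proof of Theorems \ref{th:two} and \ref{th:r}.}

\noindent{\bf Proof of Theorem \ref{th:two}.} If the $q^\nu$ are algebraic, then $2\pi\ii$, $2\pi\ii\tau_1$, $2\pi\ii\tau_2$ are logarithms of algebraic numbers, linearly independent over $\QQ$. By Baker's theorem \cite[Theorem 2.1]{Bak} they are linearly independent over $\Qb$. So the second form of (a) includes the first.

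Since $\alpha_1\neq\alpha_2$, the equation $z_2=a_2z_1+b_2$ is a non-trivial real relation between $1,\tau_1,\tau_2$. Under (a), one of $a_2,b_2$ is therefore transcendental. By Lemma \ref{le:adm}, the space given by (\ref{eq:X}) is admissible under (a) as well as under (b). It has $\delta=1$, and $\ell=n$ or $n+1$. Proposition \ref{pr:main} gives
\[d(z)\geq\frac{\ell(2n-\ell)}n\geq n-\frac1n.\]
As $d(z)$ is an integer, the theorem follows.

\medskip

\noindent{\bf Proof of Corollary \ref{co:eis}.} For $m\leq2$ the inequality follows from Theorem \ref{th:nes}. For $m\geq3$ take $K=\QQ^m$ and $q_j=e^{2\pi\ii z_j}$. The point $z$ has rank $2$. Pairwise independence means that the $\alpha_j$ are distinct, so $z$ is non-degenerate and Theorem \ref{th:two} applies.

The inequality holds for every subfamily of the $q_j$. Rado's theorem \cite{Rad} states that finitely many subsets of a matroid have an independent transversal if the union of any $j$ of them has rank at least $j$. Applied to algebraic independence, it gives the last assertion.

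\medskip

\noindent{\bf Proof of Theorem \ref{th:r}.} {\bf (1)}. We first check the assertion on simplicity. Suppose that some $z_j$ is transcendental and that $A_z$ has an endomorphism $\eps$ which is neither zero nor an isogeny. Repeat the argument of Lemma \ref{le:app} in situation (II), with $z'=z$. The cases of an essential diagonal block and of distinct poles would make all the $z_j$ algebraic. So any two coordinates are related by an affine composite along a path, and all are transcendental.

The affine map over $\Qb$ which takes $z_j$ to $z_i$ is then unique. Hence the Galois group permutes these maps as it permutes the indices. Summing over $i$, we find $\beta,\beta'\in K$ such that $\tr z=\beta_jz_j+\beta'_j$ for all $j$. Here $\beta\neq0$, because $\tr z$ is not real. Thus $z$ has rank $1$, a contradiction.

If the $q^\nu$ are algebraic, the Gelfond--Schneider theorem shows that $\tr z$ is transcendental, so some $z_j$ is.

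\medskip

\noindent{\bf (2)}. Let $\NN X_2\subset X_1$, with $0<\ell\leq n$ in (\ref{eq:ld}). Then $\delta>0$, since $A_z$ is simple. The orthogonal spaces for the trace form satisfy $\NN X_1^\perp\subset X_2^\perp$. They define a space of dimension $2n-\ell$ and defect $\delta$, which is admissible by Lemma \ref{le:adm}. Proposition \ref{pr:main} gives
\begin{equation}\label{eq:gen}
d(z)\geq\frac{\ell(2n-\ell)}{n\delta}\geq\frac\ell\delta.
\end{equation}
For $X_2=\QQ$ and $X_1=\NN$ we have $\ell=r+1$ and $\delta=r-1$. The middle term exceeds $2$ exactly when $(r+1)^2<4n$. This proves the second inequality of the theorem, and also that $d(z)\geq1$ in all cases.

\medskip

\noindent{\bf (3)}. For the first inequality we may suppose that $r\geq3$, by Theorem \ref{th:two}. Let $\NN^j$ be the span of the products of $j$ elements of $\NN$, and put $h(j)=\dim\NN^j$. The monomials in $\beta_1,\ldots,\beta_r$ which are not combinations of lexicographically smaller ones of the same degree form bases of these spaces. Their set of exponents is closed under division of monomials. Summing over the exponents $\mu$ and $\mu'$ of this set, of degrees $j$ and $j-1$, we get
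\[j\,h(j)=\sum_\mu\sum_i\mu_i\leq\sum_{\mu'}\sum_i(\mu'_i+1)=(j+r-1)\,h(j-1).\]
Let $j\geq0$ be the largest integer with $2\binom{j+r-1}{r-1}\leq n$. If $j\geq1$, we can use (\ref{eq:gen}) with $X_2=\NN^{j-1}$ and $X_1=\NN^j$. We obtain
\[d(z)\geq\frac{h(j)+h(j-1)}{h(j)-h(j-1)}\geq1+\frac{2j}{r-1},\]
and the resulting bound also holds for $j=0$. Finally $n<2\binom{j+r}{r-1}$, whence
\[n^{1/(r-1)}<\sqrt2\,e\,\frac{j+r}{r-1}\leq\frac{3e}{\sqrt2}\Bigl(1+\frac{2j}{r-1}\Bigr)<6\,d(z).\]
The theorem is proved.

\section{Points of arbitrary rank.}\label{s:line}

We prove a slightly more precise form of Theorem \ref{th:line}.

\begin{Proposition}\label{pr:line}
Let $K$ be a field, and let $z,z^*\in\HH^n$ satisfy $z_1\neq z_1^*$ and $z_j=z_j^*$ for $j\geq2$. The field generated by $k(z)$, $k(z^*)$ and $2\pi\ii(z_1-z_1^*)$ has transcendence degree at least $n$.
\end{Proposition}

\noindent{\bf Proof.} Let $k$ be the algebraic closure of this field. Take $A=A_z\times A_{z^*}$, and let $X$ be the diagonal of $H=K^2\oplus K^2$. Then $g=\ell=2n$, $f=n-1$ and $\delta=2$. The space $X_\CC$ has the equations
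\[y=y^*,\qquad2\pi\ii(x+zy)-2\pi\ii(x^*+z^*y^*)=2\pi\ii(z-z^*)y,\]
so it is defined over $k$ by Proposition \ref{pr:dR}. By Proposition \ref{pr:main}, it is enough to show that no large $t$ is obstructed.

Let $J',\eps$ satisfy (\ref{eq:obs}). For a subspace $Y$ of $H$ such that $Y_\RR$ is stable under $J'$, put $\mu(Y)=2\dim(X\cap Y)-\dim Y$. Then $\mu(\ker\eps)>0$, and
\[\mu(Y+Y')+\mu(Y\cap Y')\geq\mu(Y)+\mu(Y').\]
There is thus a largest space $Y_0$ at which $\mu$ is maximal. The group $K^\times$ preserves $X$ and commutes with $J'$. So it preserves $Y_0$, which is a $K$-subspace of $K^4$. Its dimension over $K$ is even, because it is stable under $J'$. Now $\mu(Y_0)>0$ forces $Y_0=X$. But $X_\RR$ is not stable under $J$, hence not under any $J'$ close to $J$. This proves the proposition, and Theorem \ref{th:line}.

\medskip

\noindent{\bf Proof of Corollary \ref{co:line}.} Two distinct points of the line satisfy $d(z)+d(z^*)\geq n-1$, which gives the first assertion. If $\phi$ is quasi-modular with algebraic Fourier coefficients, so is $z\mapsto\overline{\phi(-\bar z)}$. Hence $d(-\bar z)=d(z)$, and the second assertion follows by taking $z^*=-\bar z$.

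\section{Appendix.}

The following lemma is a form of Philippon's criterion \cite{PhC} which uses only a finite range of parameters at a time, as in Jabbouri \cite{Jab}. We include its deduction from elimination theory.

\begin{Lemma}\label{le:crit}
Let $\theta\in\CC^m$, let $V$ be its Zariski closure over $\QQ$, and let $c,\eta>0$ and $\kappa>1$. Suppose that there are arbitrarily large integers $t_0$ with the following property: for every integer $t\in[t_0,t_0^{2\kappa}]$ and every $\theta'\in V(\CC)$ with $|\theta'-\theta|\leq\exp(-\eta t^\kappa)$, some $Q\in\ZZ[Y_1,\ldots,Y_m]$ satisfies (\ref{eq:Q}). Then $\dim V\geq\kappa-1$.
\end{Lemma}

\noindent{\bf Proof.} Put $\omega=(1,\theta)$. An unmixed homogeneous ideal $I$ of $\QQ[Y_0,\ldots,Y_m]$ has a degree, a logarithmic height $h(I)\geq0$ and an absolute value $|I(\omega)|$. We put $\size I=\deg I+h(I)$. For a non-constant form $Q$ over $\ZZ$, the normalized value $\|Q\|_\omega$ is at most $|Q(\omega)|$. Let $\pp$ be a homogeneous prime ideal, and $\rho$ the projective distance from $\omega$ to its zeros. Propositions 4.7, 4.11 and 4.13 of \cite[Chapter 3]{NP} give the following, with constants depending only on $m$.
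\begin{itemize}
\item[(i)] If the $\pp_i$ are the primes of $I$, with exponents $k_i$, then $\sum k_i\size\pp_i\ll\size I$ and $\sum k_i\log|\pp_i(\omega)|\leq\log|I(\omega)|+O(\size I)$.
\item[(ii)] Let $Q\notin\pp$. Put $\mu=\|Q\|_\omega$ if $\rho<\|Q\|_\omega$, and $\mu=|\pp(\omega)|$ otherwise. If $\dim\pp\geq1$, there is an unmixed ideal $I$ with the same zeros as $(\pp,Q)$, such that
\[\size I\ll\size\pp\cdot\size Q,\qquad\log|I(\omega)|\leq\log\mu+O(\size\pp\cdot\size Q).\]
If $\dim\pp=0$, the last inequality holds with $|I(\omega)|$ replaced by $1$.
\item[(iii)] $\deg\pp\cdot\log\rho\leq(1+\dim\pp)^{-1}\log|\pp(\omega)|+O(\size\pp)$.
\end{itemize}

Suppose that $d=\dim V<\kappa-1$. Take $t_0$ large, and put $t=\lfloor t_0^{2\kappa}\rfloor$, $S=t\log t$ and $U=\eta t^\kappa$. Then $S^{d+1}=o(U)$. We construct, for $0\leq j\leq d$, primes $\pp_0\subset\cdots\subset\pp_j$ with $\dim\pp_j=d-j$ and
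\[\size\pp_j\ll S^j,\qquad-\log|\pp_j(\omega)|\gg US^{-j}\size\pp_j.\]
The constants are independent of $t_0$. For $\pp_0$ we take the homogeneous ideal of $\omega$, for which $|\pp_0(\omega)|=0$.

Given $\pp_j$, (iii) shows that $-\log\rho\gg US^{-j}\geq t$. A nearest zero is thus an affine point $\theta'\in V(\CC)$, with $|\theta'-\theta|\asymp\rho$. Let $t'\leq t$ be the largest integer such that $|\theta'-\theta|\leq\exp(-\eta t'^\kappa)$. Then $t'\geq t_0$. Take the polynomial provided for $t'$ and $\theta'$, and let $Q$ be the cube of its homogenization. We have $Q\notin\pp_j$ and $\size Q\ll S$.

If $t'<t$, then $\|Q\|_\omega\leq\exp(-\frac32\eta t'^\kappa)\leq\rho$, by the maximality of $t'$. If $t'=t$, then $\|Q\|_\omega\leq e^{-U}$. In both cases $\mu\leq\max(|\pp_j(\omega)|,e^{-U})$, so that
\[-\log\mu\gg US^{-j}\size\pp_j.\]
The error term $O(S\size\pp_j)$ of (ii) is negligible in comparison. If $j<d$, we obtain $\size I\ll S^{j+1}$ and $-\log|I(\omega)|\gg US^{-j-1}\size I$. By (i), one of the primes of $I$ can be taken for $\pp_{j+1}$. For $j=d$, the last clause of (ii) gives a contradiction. The lemma is proved.

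\end{document}
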